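\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\VV}{\mathcal V}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\vre}{\varepsilon}
\newcommand{\wt}{\widetilde}

\title{On the failure of measure rigidity for real Rel flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the analogue of Ratner's measure classification theorem is false for real Rel flows on strata of translation surfaces. We construct uncountably many ergodic invariant probability measures which have full support, are singular with respect to the Masur-Veech measure, and accumulate on it. They are weakly mixing but not mixing. Almost every surface has no horizontal saddle connections, an ergodic horizontal flow, and a dense $\SL_2(\R)$-orbit. Flows with such measures exist on every non-hyperelliptic component of every stratum with at least two singularities, except possibly $\HH(a,b)$ with $a,b$ odd. For many of these flows we also find an infinite-dimensional convex set of invariant measures, containing the Masur-Veech measure, in which the ergodic measures are dense.
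\end{abstract}

\maketitle

\section{Introduction}
Let $\HH$ be a connected component of a stratum $\HH(a_1,\dots,a_k)$ of area-one translation surfaces, with labeled singularities of orders $a_i>0$, and let $m_\HH$ be its Masur-Veech measure. Sliding the singularities horizontally relative to one another, with the absolute periods held fixed, gives the \emph{real Rel action} of a group $Z\cong\R^{k-1}$. It is defined almost everywhere, commutes with the horocycle flow, and is dilated by the geodesic flow. Chaika and Weiss \cite{CW} proved that every one-parameter subgroup of $Z$ acts on $(\HH,m_\HH)$ with zero entropy and is mixing of all orders. (The measure classification on which their mixing theorem was conditional has since appeared in \cite{BEFR}.)

In all these respects real Rel flows resemble unipotent flows. It is therefore natural to ask whether they obey an analogue of Ratner's theorem \cite{Ratner}, as the group $G=\SL_2(\R)$ does by the work of Eskin and Mirzakhani \cite{EM}. The weakest such statement would be that $m_\HH$ is the only ergodic measure of full support. We show that even this fails.

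Let $Z_0\subset Z$ be a nontrivial connected subgroup. Put two singularities in the same \emph{class} if no element of $Z_0$ moves them with respect to each other. Denote the number of classes by $r$, so that $r\ge2$. We say that $Z_0$ is \emph{even} if in each class the orders of the singularities have an even sum.

\begin{thm}\label{thm: main}
Let $\HH$ be a non-hyperelliptic component and let $Z_0$ be even. If every class consists of a single singularity of order $2$, assume that $\HH$ has odd spin parity. Then every weak-* neighborhood of $m_\HH$ contains a Cantor set of $Z_0$-invariant ergodic probability measures $\mu$, whose $Z_0$-actions are pairwise non-isomorphic, and each of which satisfies:
\begin{enumerate}
\item[(a)] the support of $\mu$ is $\HH$;
\item[(b)] $\mu$ is carried by a set of Hausdorff dimension at most $2r-2$, and in particular is singular with respect to $m_\HH$;
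\item[(c)] $\mu$-a.e.\ surface has no horizontal saddle connections, has an ergodic horizontal flow, and has a dense $G$-orbit;
\item[(d)] the $Z_0$-action on $(\HH,\mu)$ is weakly mixing and is not mixing.
\end{enumerate}
\end{thm}

The smallest example is the real Rel flow on $\HH^{\mathrm{odd}}(2,2)$. When all the $a_i$ are even, every $Z_0$ is even, including $Z$ itself. Moreover, unless $k=2$ and both orders are odd, the singularities can be divided into two nonempty sets of even total order. So outside that case the theorem applies to at least one flow on every non-hyperelliptic component with $k\ge2$. This includes the principal strata in all genera $g\ge3$.

By the theorems of Mozes and Shah \cite{MS} for unipotent flows, and of Eskin, Mirzakhani and Mohammadi \cite{EMM} for $G$, a probability measure which is a limit of ergodic measures is ergodic. For flows with two classes we obtain the opposite behavior.

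\begin{thm}\label{thm: convex}
In the setting of Theorem \ref{thm: main}, suppose that $r=2$ and that the stratum is not $\HH(2,2)$. Then there is an infinite-dimensional convex set $\CC$ of $Z_0$-invariant probability measures, containing $m_\HH$, in which the ergodic measures satisfying {\rm(a)--(d)} are dense.
\end{thm}

For individual trajectories, the theorems have the following consequence.

\begin{cor}\label{cor: orbits}
Let $Z_0=\R v$ be as in Theorem \ref{thm: main}. There are surfaces whose $Z_0$-orbit is dense in $\HH$ and equidistributed with respect to a singular measure. For $q$ in a residual subset of $\HH$, the averages $\frac1T\int_0^T\delta_{\Rel_{tv}(q)}\,dt$ accumulate at $m_\HH$ and at uncountably many measures satisfying {\rm(a)--(d)}. In the setting of Theorem \ref{thm: convex} they accumulate at every element of $\CC$.
\end{cor}

Several kinds of non-homogeneous behavior of real Rel flows were already known. Hooper and Weiss \cite{HW} found divergent trajectories, and Ospina \cite{O1} found trajectories which are neither divergent nor recurrent. The closest earlier work is \cite{O2}, where Ospina constructs orbit closures in $\HH(1,1)$ with no affine structure, and trajectories which equidistribute towards a measure whose support does not contain them. The limiting measures there are the flat measures on closed Rel leaves. His constructions use the tremors of Chaika, Smillie and Weiss \cite{CSW}, and rest on surfaces whose horizontal flow is not ergodic. One can also obtain singular ergodic measures by moving a branch point over a suitable non-uniquely ergodic surface, but these live on a closed leaf in a locus of covers. By (a) and (c), the measures of Theorem \ref{thm: main} have neither origin. For the horocycle flow, non-ergodic limits of ergodic measures were found by Chaika, Khalil and Smillie \cite{CKS}.

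The parity hypothesis is essential to our method. We do not know whether Theorem \ref{thm: main} holds for groups which are not even, or on the components it excludes. In particular we prove nothing about $\HH(1,1)$.

\subsection{Outline}
We describe the idea for $r=2$. Given a surface $X$ and a point $z\in X$, cut $X$ along a horizontal segment starting at $z$ and reglue by an interval exchange $\sigma$, which we call a \emph{seam}. A Rel flow moves the seam exactly as it would move a marked point. Choosing $z$ at random therefore gives an invariant measure $\nu(X;\sigma)$, which depends continuously on $X$. When $X$ is itself a torus with a seam, the two seams play symmetric roles. The same measure can then be perturbed in a second way, by treating the other seam as the marked point. Since tori with a seam are dense in their stratum, the two perturbations can be alternated indefinitely. We show that a generic element of the closure of this family of measures has the required properties.

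The scheme belongs to the tradition of the approximation method of Anosov and Katok \cite{AK}, and of the slit constructions of Veech \cite{Veech69} and of Masur and Smillie (see \cite{MT}). The category arguments in \S\ref{sec: proofs} are of a classical kind. The main difficulty is to obtain full support.

After some background in \S\ref{sec: prelims}, we introduce seams in \S\ref{sec: seams} and the space of measures $\CC$ in \S\ref{sec: simple}. In \S\ref{sec: stretch} we show how to lengthen a seam while hardly changing the surface. In \S\ref{sec: amalgam} we use this to combine any two measures into one. The case in which every class is a double zero needs a different argument, given in \S\ref{sec: double}. The main results are proved in \S\ref{sec: proofs}, and in \S\ref{sec: components} we check that the construction reaches all the components claimed. The mixing theorem of \cite{CW} is used only to show that $m_\HH\in\CC$.

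\section{Preliminaries about translation surfaces}\label{sec: prelims}
\subsection{Strata}\label{subsec: strata}
We refer to \cite{MT, BSW} for strata and period coordinates. Set
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\quad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad
U=\{u_s\},\quad P=\{g_tu_s\}.
\]
Auxiliary surfaces will sometimes have area different from one. Statements about area-one surfaces carry over to any fixed area by vertical rescaling. Tori have no marked points. A surface is called \emph{aperiodic} if it has no horizontal cylinder, and \emph{ergodic} or \emph{weakly mixing} if its horizontal flow has that property with respect to area. Ergodic surfaces are aperiodic.

We use the following known facts.
\begin{enumerate}
\item[(F1)] The horocycle flow is ergodic on the space of tori and on each component of a stratum \cite{Masur, Veech82}. Thus for a nonempty open set $O$, the open set $UO$ is conull, and hence dense.
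\item[(F2)] In genus at least two, weakly mixing surfaces are dense in every component \cite{AF}.
\item[(F3)] Every component contains a surface made of one horizontal cylinder \cite{KZ}.
\item[(F4)] In genus $g\ge3$, a stratum with a singularity of odd order has exactly one non-hyperelliptic component. If all orders are even, the non-hyperelliptic components are distinguished by spin parity. Hyperelliptic components occur only in $\HH(2g-2)$ and $\HH(g-1,g-1)$, and in the latter the involution exchanges the singularities. Tori and surfaces in $\HH(2)$ are odd. In $\HH(4)$ and $\HH(2,2)$ the hyperelliptic component is even and the other component is odd. See \cite{KZ}. Labeling the singularities creates no new components \cite{Boissy}.
\end{enumerate}

Call a surface $q$ \emph{generic} if the horizontal components of the periods of a basis of its integral relative homology are linearly independent over the real algebraic numbers. Generic surfaces form a $G_\delta$ set.

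\begin{prop}\label{prop: generic}
If $q$ is a generic surface in a component $\HH'$, then
\begin{equation}\label{eq: EMM}
\frac1T\int_0^T\!\!\int_0^1\delta_{g_tu_sq}\,ds\,dt\longrightarrow m_{\HH'}\qquad (T\to\infty).
\end{equation}
In particular $Pq$ is dense, and for each nonempty open $O\subset\HH'$, the set of $t>0$ for which $Ug_tq$ meets $O$ has density one.
\end{prop}

\begin{proof}
Proper $G$-orbit closures are cut out in period coordinates by linear equations with real algebraic coefficients \cite{EMM, Wright}, so none contains $q$. Now \eqref{eq: EMM} is \cite[Thm.~2.10]{EMM}. For the last assertion, apply \eqref{eq: EMM} to the open conull set $UO$.
\end{proof}

\subsection{Real Rel and its invariant measures}\label{subsec: rel}
Identify $Z$ with $\R^k/\R(1,\dots,1)$, the $i$th coordinate being the horizontal displacement of the $i$th singularity. From now on $\HH$ and $Z_0$ are as in Theorem \ref{thm: main}. Let $\kappa_j$ be the list of orders in the $j$th class. Let $Z_1\supset Z_0$ be the group of elements of $Z$ which are constant on each class. Fix $v\in Z_0$ whose values $v_1,\dots,v_r$ on the classes are distinct.

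Let $\hat\HH\subset\HH$ be the set of surfaces with no horizontal saddle connection joining different classes. It is a $P$-invariant conull $G_\delta$ set. The group $Z_1$ acts on it continuously, preserving horizontal saddle connections and their lengths \cite[\S4 and Thm.~6.1]{BSW}. The space $\Prob(\hat\HH)$ of probability measures on $\hat\HH$, with the weak topology, is Polish. Its topology is the one induced from $\Prob(\HH)$, and the $Z_1$-invariant measures form a closed subset.

\section{Seams}\label{sec: seams}
\subsection{Closing up a slit}
Let $X$ be a translation surface. Suppose that the horizontal segment of length $L$ starting at $z\in X$ is embedded and contains no singularity. Cutting along it produces a slit with a lower side and an upper side. An \emph{insert} $K$ of length $L$ is a rule for closing up such a slit, and we write $X\oplus_zK$ for the resulting surface. We need three kinds of inserts.
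\begin{enumerate}
\item A \emph{seam} is an interval exchange $\sigma$ of $[0,L]$. The point $u$ of the lower side is glued to the point $\sigma(u)$ of the upper side. The exchanged intervals are the \emph{edges} of $\sigma$, and we require their endpoints to become singularities. We write $|\sigma|=L$.
\item A \emph{double seam} $\rho$ is an interval exchange of $[0,L]\sqcup[0,L']$, subject to the same requirement. It glues the lower sides of slits in two tori $Y,Y'$ to their upper sides, giving a surface $Y\oplus_\rho Y'$, which we require to be connected. Fixing $Y'$ gives an insert $K_{Y'}$ of length $L$. Fixing $Y$ gives an insert $K'_Y$ of length $L'$.
\item A \emph{cylinder} $B$ is a parallelogram whose horizontal sides, of length $L$, are glued to the sides of the slit, and whose other two sides are glued to each other. This creates one singularity of order $2$.
\end{enumerate}
The orders of the new singularities depend only on the insert, which is understood to carry their labels. The surgery takes place in a thin rectangle around the slit. Hence it remains defined, and its result varies continuously, under small changes of $X$, of $z$, and of the continuous parameters of $K$.

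For a torus $Y$ we write $Y\oplus K$, since $z$ is irrelevant. The component containing $Y\oplus\sigma$ does not depend on $Y$, as one sees by shrinking $\sigma$ before moving $Y$. We call it the \emph{type} of $\sigma$. The same argument applies to double seams. Note that
\[
u_s(Y\oplus\sigma)=(u_sY)\oplus\sigma,\qquad g_t(Y\oplus\sigma)=(g_tY)\oplus e^t\sigma,
\]
where $e^t\sigma$ is the dilated seam, and that there are similar formulas for double seams. A seam alters the horizontal flow only on a null set.

\begin{lem}\label{lem: density}
Let $O,\wt O$ be nonempty open subsets of a component $\HH'$ of genus at least two.
\begin{enumerate}
\item[(a)] There are a seam $\sigma$ and aperiodic tori $Y,\wt Y$ with $Y\oplus\sigma\in O$ and $\wt Y\oplus\sigma\in\wt O$.
\item[(b)] Suppose $\HH'$ contains a surface formed from two tori by a double seam, and let $b\in(0,1)$. Then there are a double seam $\rho$ and aperiodic tori $Y,\wt Y$ of area $1-b$ and $Y',\wt Y'$ of area $b$, with $Y\oplus_\rho Y'\in O$ and $\wt Y\oplus_\rho\wt Y'\in\wt O$.
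\end{enumerate}
\end{lem}

\begin{proof}
Take a one-cylinder surface in $\HH'$. Each horizontal saddle connection occurs once on the top and once on the bottom of the cylinder. Close the cylinder to a torus by the translation matching the two copies of one of them. The others fill a slit, so the surface has the form $Y\oplus\sigma$.

In both cases we now have a surface in $\HH'$ of the required form. A small change of the horizontal periods, with the vertical periods fixed, keeps the edges horizontal. Each slit torus remains a flat surface with no interior singularities and with the same boundary angles. The two sides of its slit are homologous, so they still have equal lengths. Thus the form is preserved, and we may assume that the surface is generic. Rescaling each torus vertically gives the prescribed areas without changing the horizontal periods.

By (F1) there is $s$ with $O\cap u_{-s}\wt O\ne\varnothing$. By Proposition \ref{prop: generic} this set contains a surface $q$ in the $P$-orbit of our surface. Then $q$ and $u_sq$ have the same seam or double seam. A small perturbation makes the tori aperiodic.
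\end{proof}

\subsection{Random inserts}
Let $\mathbf K=(K_1,\dots,K_n)$ be inserts. A tuple $(z_1,\dots,z_n)\in X^n$ is \emph{admissible} if the corresponding segments are embedded, pairwise disjoint and free of singularities. Restrict the normalized product of area measures to the admissible tuples, and let $\nu(X;\mathbf K)$ be its image under
\[
(z_1,\dots,z_n)\mapsto X\oplus_{z_1}K_1\cdots\oplus_{z_n}K_n.
\]
Its total mass $\|\nu(X;\mathbf K)\|$ is at most one, with equality if $X$ is aperiodic.

If $Y$ is an aperiodic torus and $K_j$ is a seam, then translating $z_j$ to the origin of $Y$ gives the \emph{exchange identity}
\begin{equation}\label{eq: exchange}
\nu(Y;K_1,\dots,K_n)=\nu(Y\oplus K_j;K_1,\dots,K_{j-1},K_{j+1},\dots,K_n).
\end{equation}
The left side is symmetric in the inserts. The right side sees $Y$ and $K_j$ only through the surface $Y\oplus K_j$.

\begin{lem}\label{lem: continuity}
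Suppose $X_i\to X$ and $\mathbf K_i\to\mathbf K$.
\begin{enumerate}
\item[(a)] For every bounded continuous $f$,
\[
\limsup_{i\to\infty}|\nu(X_i;\mathbf K_i)(f)-\nu(X;\mathbf K)(f)|\le\|f\|_\infty\bigl(1-\|\nu(X;\mathbf K)\|\bigr).
\]
In particular, if $X$ is aperiodic then $\nu(X_i;\mathbf K_i)\to\nu(X;\mathbf K)$.
\item[(b)] Suppose $X$ is ergodic, and $E_i\subset X_i$ are invariant under the horizontal flow, with areas bounded away from zero. Then the convergence in {\rm(a)} still holds if the points $z_1,\dots,z_n$ are chosen independently and uniformly in $E_i$ rather than in $X_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose piecewise affine homeomorphisms $h_i:X\to X_i$ with derivatives tending to the identity. For $\mathbf z\in X^n$, let $F_i(\mathbf z)$ be the value of $f$ on the surface obtained by surgery at $h_i(\mathbf z)$, or zero if this tuple is not admissible. Define $F$ in the same way using $X$. Then $|F_i|\le\|f\|_\infty$, and $F_i\to F$ pointwise on the admissible tuples of $X$. This gives (a).

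In (b) we have $F_i\to F$ in $L^2(X^n)$. The densities of the uniform measures on $E_i$, pulled back to $X$, are bounded. Any weak limit of them is constant along horizontal segments in every flat rectangle, and so is constant by ergodicity. Hence these densities, and their tensor powers, converge weakly to the uniform density. This gives (b).
\end{proof}

\section{Simple measures}\label{sec: simple}
Since $Z_0$ is even, each $\HH(\kappa_j)$ is a nonempty stratum of genus at least two. The following statement will be proved in \S\ref{sec: components}.

\begin{prop}\label{prop: components}
One can number the classes and choose components $\HH_j\subset\HH(\kappa_j)$ so that:
\begin{enumerate}
\item[(i)] if $X\in\HH_1$ and $\sigma_j$ has type $\HH_j$, then all the surfaces $X\oplus_{z_2}\sigma_2\cdots\oplus_{z_r}\sigma_r$ lie in $\HH$;
\item[(ii)] either $\kappa_j=(2)$ for all $j$, or $\HH_1$ contains a surface formed from two tori by a double seam.
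\end{enumerate}
\end{prop}

Fix such a choice. A seam with index $j$ will always have type $\HH_j$, and $\bs$ will denote a tuple $(\sigma_2,\dots,\sigma_r)$. A \emph{simple measure} is a measure $\nu(X;\bs)$ with $X\in\HH_1$ aperiodic. We call it \emph{toral} if $X=Y\oplus\sigma_1$ for a torus $Y$, so that it equals $\nu(Y;\sigma_1,\dots,\sigma_r)$.

For almost every tuple, the slits lie on distinct horizontal leaves containing no singularities of $X$. The resulting surface then lies in $\hat\HH$. Sliding the slits horizontally leaves all periods unchanged, except that it displaces the classes relative to one another. It is therefore the $Z_1$-action. We conclude:
\begin{itemize}
\item Simple measures are $Z_1$-invariant elements of $\Prob(\hat\HH)$.
\item With respect to $\nu(X;\bs)$, the flow $\Rel_{tv}$ is a factor of the product of $r-1$ copies of the horizontal flow on $X$, run at the nonzero speeds $v_j-v_1$.
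\item With respect to a toral measure, it is a factor of a linear flow on $Y^r$.
\end{itemize}

\emph{Let $\CC$ be the closure of the set of simple measures in $\Prob(\hat\HH)$.} This is a Polish space of $Z_1$-invariant measures. The set of simple measures is $P$-invariant, and hence so is $\CC$.

\begin{lem}\label{lem: dense families}
Each of the following families of simple measures is dense in $\CC$:
\begin{enumerate}
\item[(i)] the toral measures;
\item[(ii)] those for which $X$ is weakly mixing;
\item[(iii)] those for which almost every surface is generic.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem: continuity}(a) we may perturb $X$, among aperiodic surfaces, and the edge lengths. So (i) follows from Lemma \ref{lem: density}(a), and (ii) from (F2).

For (iii), arrange that the basic horizontal periods of $X$ and all the edge lengths are linearly independent over the real algebraic numbers. For almost every tuple, this remains true after adding the horizontal periods of paths from a singularity of $X$ to $z_2,\dots,z_r$. All these numbers are horizontal periods of the new surface. Let $d_j$ be the rank of relative homology in $\HH_j$. A seam of type $\HH_j$ has $d_j-2$ edges, so our list has $d_1+\sum_{j\ge2}(d_j-1)$ entries. This is the rank of relative homology in $\HH$.
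\end{proof}

\begin{prop}\label{prop: MV}
Every nonempty open subset of $\HH$ has positive measure for some simple measure. Moreover, $m_\HH\in\CC$.
\end{prop}

\begin{proof}
Take $\nu$ as in Lemma \ref{lem: dense families}(iii). By \eqref{eq: EMM} and dominated convergence,
\begin{equation}\label{eq: averages}
\frac1T\int_0^T\!\!\int_0^1(g_tu_s)_*\nu\,ds\,dt\longrightarrow m_\HH.
\end{equation}
This proves the first assertion.

Let $f_1,\dots,f_n\in C_c(\HH)$ and $\vre>0$. By \cite[Thm.~1.1]{CW}, the flow $\Rel_{tv}$ is ergodic for $m_\HH$. So for large $S$ the bounded continuous function
\[
F(q)=\sum_i\Bigl|\frac1S\int_0^Sf_i(\Rel_{tv}(q))\,dt-m_\HH(f_i)\Bigr|
\]
on $\hat\HH$ satisfies $m_\HH(F)<\vre$. By \eqref{eq: averages}, some simple measure $\nu'=(g_tu_s)_*\nu$ has $\nu'(F)<\vre$. Since $\nu'$ is invariant, $|\nu'(f_i)-m_\HH(f_i)|<\vre$ for all $i$.
\end{proof}

\section{Stretching a seam}\label{sec: stretch}
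The surface $Y\oplus\sigma$ is far from determining the torus $Y$ and the seam $\sigma$, even approximately. We now make use of this freedom.

Let $e$ be an edge of a seam $\sigma$, on which $\sigma(u)=u+a$. For $s>0$, let $\sigma^s$ be the seam obtained by lengthening $e$ by $s$. It has the same type as $\sigma$.

\begin{lem}\label{lem: stretch}
Let $Y$ be a horizontally periodic torus of circumference $\ell>|\sigma|$ and height $h$, and let $O$ be a neighborhood of $Y\oplus\sigma$. There is $\delta>0$ with the following property. If
\[
s=n(\ell-a)+\delta'\qquad\text{with } n\in\N,\ \ 0<\delta'<\delta,
\]
then there are aperiodic tori $W$, of the same area as $Y$ and arbitrarily close to $u_{-s/h}Y$, such that $W\oplus\sigma^s\in O$.
\end{lem}

\begin{proof}
Write $Y=\R^2/\langle(\ell,0),(\tau,h)\rangle$. For small $\eta>0$ put $Y_\eta=\R^2/\langle(\ell,\eta),(\tau,h)\rangle$, with slit $[0,|\sigma|]\times\{0\}$. Take $u$ in the interior of $e$. The segment from $(u+a,0)$ to $(u+\ell,\eta)$ leaves the upper side of the slit at $\sigma(u)$ and returns to the lower side at $u$. For small $\eta$ it meets no other lift of the slit. It thus defines a simple closed geodesic $c$ on $Y_\eta\oplus\sigma$, with holonomy $(\ell-a,\eta)$, which crosses $e$ once and crosses no other edge. The isotopy class of $c$ in the complement of the singularities does not depend on $\eta$.

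Cut along $c$ and insert the cylinder spanned by $(\ell-a,\eta)$ and $(s,0)$. Call the result $M_\eta$. We describe it in two ways.

First, the insertion lengthens $e$ by $s$ and leaves the other edges alone. The complement of the edges is again a slit torus. So $M_\eta=W_\eta\oplus\sigma^s$ for a torus $W_\eta$. A loop with holonomy $(\ell,\eta)$ can be chosen disjoint from $c$ and from the slit. A loop with holonomy $(\tau,h)$ can be chosen to pass between the two ends of the slit and to cross $c$ once, so its holonomy becomes $(\tau\pm s,h)$. The area has increased by $s\eta$, which determines the sign:
\[
W_\eta=\R^2/\langle(\ell,\eta),(\tau-s,h)\rangle\longrightarrow u_{-s/h}Y\qquad(\eta\to0).
\]

Second, the inserted cylinder is also spanned by $(\ell-a,\eta)$ and
\[
(s,0)-n(\ell-a,\eta)=(\delta',-n\eta).
\]
Insert instead the cylinder with crossing vector $t(\delta',-n\eta)$, for $t\in[0,1]$. This gives a path from $Y_\eta\oplus\sigma$ to $M_\eta$. Along it, the period of a relative class $\gamma$ changes by $t(\delta',-n\eta)$ times the intersection number of $\gamma$ with $c$. Choose $\delta$ small in terms of $O$, and then $\eta$ small in terms of $s$. The periods along the whole path then lie in a prescribed small ball around those of $Y\oplus\sigma$. Period coordinates are a local homeomorphism, so the path stays in the corresponding chart, and $M_\eta$ is as close to $Y\oplus\sigma$ as required.

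Finally, rescale vertically by a factor tending to $1$ to correct the area, and perturb the torus to make it aperiodic.
\end{proof}

\begin{cor}\label{cor: decouple}
Let $\sigma$ be a seam. For $i=1,2$, let $Y_i$ be a torus in which the slit embeds, let $O_i$ be a neighborhood of $Y_i\oplus\sigma$, and let $Q_i$ be any nonempty open set of tori with the same area as $Y_i$. Then there are a seam $\sigma^*$ of the same type as $\sigma$, and aperiodic tori $W_i\in Q_i$, such that $W_i\oplus\sigma^*\in O_i$ for $i=1,2$.
\end{cor}

\begin{proof}
Since $\sigma$ is not the identity, it has an edge with $a\neq0$. By (F1) we may perturb $Y_i$ so that $UY_i$ meets $Q_i$. This is an open condition, so we may also assume that $Y_i$ is horizontally periodic, with circumference $\ell_i$ and height $h_i$, and that
\[
\frac1{\ell_1},\quad\frac1{\ell_1-a},\quad\frac1{\ell_2},\quad\frac1{\ell_2-a}
\]
are linearly independent over $\Q$. The torus $u_{-s/h_i}Y_i$ depends only on $s$ modulo $\ell_i$. By Kronecker's theorem there is a large $s$ such that, for both $i$, this torus lies in $Q_i$ and $s$ satisfies the hypothesis of Lemma \ref{lem: stretch} for $Y_i$ and $O_i$. Take $\sigma^*=\sigma^s$.
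\end{proof}

\section{Combining two measures}\label{sec: amalgam}
\begin{prop}\label{prop: amalgam}
Suppose $\HH_1$ contains a surface formed from two tori by a double seam. Let $\VV,\wt\VV$ be open subsets of $\Prob(\HH)$ which meet $\CC$, and let $b\in(0,1)$. Then there are $\alpha\in\VV$, $\wt\alpha\in\wt\VV$ and a simple measure $\nu$ such that
\[
\nu\ge(1-b)^{r-1}\alpha+b^{r-1}\wt\alpha.
\]
\end{prop}

\begin{proof}
\textbf{Step 1: common seams.} By Lemma \ref{lem: dense families} there are toral measures $\nu(Y;\sigma_1,\dots,\sigma_r)\in\VV$ and $\nu(\wt Y;\wt\sigma_1,\dots,\wt\sigma_r)\in\wt\VV$. By \eqref{eq: exchange} and Lemma \ref{lem: continuity}(a), the first measure stays in $\VV$ when we replace $(Y,\sigma_j)$ by any $(Y^*,\sigma_j^*)$ such that $Y^*$ is aperiodic and $Y^*\oplus\sigma_j^*$ is close enough to $Y\oplus\sigma_j$. The same is true of the second measure. Lemma \ref{lem: density}(a) lets us use one seam $\sigma_j^*$ for both.

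Doing this for $j=2,\dots,r$ in turn, we obtain a single tuple $\bs$ and aperiodic surfaces $X,\wt X\in\HH_1$ with
\[
\nu(X;\bs)\in\VV,\qquad\nu(\wt X;\bs)\in\wt\VV.
\]
After a further perturbation, $X$ and $\wt X$ are ergodic.

\smallskip
\textbf{Step 2: a common double seam.} Let $\rho$ be a double seam, and let $W,W'$ be aperiodic tori of areas $1-b$ and $b$. On the surface $W\oplus_\rho W'$, place the seams $\bs$ at independent uniform points of $W$, and let $\alpha(W,W';\bs)$ be the law of the result. Define $\wt\alpha(W,W';\bs)$ in the same way using points of $W'$.

Each of the two tori is invariant under the horizontal flow. So Lemma \ref{lem: continuity}(b) gives neighborhoods $O$ of $X$ and $\wt O$ of $\wt X$ such that, for any $\rho$, the first measure is in $\VV$ when $W\oplus_\rho W'\in O$, and the second is in $\wt\VV$ when $W\oplus_\rho W'\in\wt O$. By Lemma \ref{lem: density}(b) we obtain one double seam $\rho$ and aperiodic tori $Y,Y',\wt Y,\wt Y'$ with
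\begin{equation}\label{eq: step two}
\alpha(Y,Y';\bs)\in\VV,\qquad\wt\alpha(\wt Y,\wt Y';\bs)\in\wt\VV.
\end{equation}

\smallskip
\textbf{Step 3: common tori.} By \eqref{eq: exchange},
\begin{align*}
\alpha(W,W';\bs)&=\nu(W\oplus\sigma_2;K_{W'},\sigma_3,\dots,\sigma_r),\\
\wt\alpha(W,W';\bs)&=\nu(W'\oplus\sigma_2;K'_{W},\sigma_3,\dots,\sigma_r).
\end{align*}
The first measure is thus a continuous function of the pair $(W\oplus\sigma_2,W')$, and the second of the pair $(W'\oplus\sigma_2,W)$. Corollary \ref{cor: decouple} provides a seam $\sigma_2^*$ and aperiodic tori $W,W'$ satisfying
\[
W\oplus\sigma_2^*\approx Y\oplus\sigma_2,\quad W\approx\wt Y,\qquad
W'\oplus\sigma_2^*\approx\wt Y'\oplus\sigma_2,\quad W'\approx Y',
\]
to any desired accuracy. Put $\bs^*=(\sigma_2^*,\sigma_3,\dots,\sigma_r)$. By \eqref{eq: step two} and Lemma \ref{lem: continuity}(a), we can ensure that
\[
\alpha=\alpha(W,W';\bs^*)\in\VV,\qquad\wt\alpha=\wt\alpha(W,W';\bs^*)\in\wt\VV.
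\]

The surface $W\oplus_\rho W'\in\HH_1$ is aperiodic, so $\nu=\nu(W\oplus_\rho W';\bs^*)$ is simple. All the slits fall in $W$ with probability $(1-b)^{r-1}$, and they all fall in $W'$ with probability $b^{r-1}$. This gives the inequality.
\end{proof}

\begin{cor}\label{cor: amalgam}
Under the hypothesis of Proposition \ref{prop: amalgam}, for every nonempty open $O\subset\HH$ the set $\{\mu\in\CC:\mu(O)>0\}$ is dense in $\CC$. If $r=2$ then $\CC$ is convex.
\end{cor}

\begin{proof}
The set $\wt\VV=\{\mu:\mu(O)>0\}$ is open, and meets $\CC$ by Proposition \ref{prop: MV}. Apply Proposition \ref{prop: amalgam} with $\VV$ a small neighborhood of a given element of $\CC$, and with $b$ small. This gives the first assertion. When $r=2$, comparing total masses shows that $\nu=(1-b)\alpha+b\wt\alpha$. Shrinking $\VV$ and $\wt\VV$ to two points of $\CC$ gives convexity.
\end{proof}

\section{The case of double zeros}\label{sec: double}
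In this section $\kappa_j=(2)$ for all $j$. A surface in $\HH(2)$ cannot be formed from two tori by a double seam, so we will use a cylinder in place of the second torus. Each seam now interchanges two edges, and we identify it with the pair $(\lambda_1,\lambda_2)$ of their lengths.

Let $B$ be a cylinder of circumference $\ell$ and area $b$, and let $Y$ be a torus of area $1-b$. Cut $Y\oplus B$ along $r-1$ closed horizontal leaves of $B$. Reglue each of them by exchanging three arcs, with their order reversed. We call the result a \emph{stack} of type $(\ell,b)$. Each regluing is the insertion of a seam combined with a twist, so stacks lie in $\HH$.

A stack is described by $Y$, by $r-1$ triples of arc lengths, each with sum $\ell$, and by the heights and twists of the $r$ cylinders into which $B$ has been cut. Twists lie in $\R/\ell\Z$. At the reglued leaves they are measured from the initial point of the three arcs, in their order on the relevant side.

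For a seam $\sigma=(\lambda_1,\lambda_2)$, set
\[
(p,q)=(\lambda_2+\ell,\ \lambda_1+\lambda_2).
\]
Apply the Euclidean algorithm to this pair, subtracting the smaller entry from the larger at each step. The algorithm visits the region $\{p_0,q_0<\ell<p_0+q_0\}$ at most once. If it does so at $(p_0,q_0)$, define
\[
\mathbf t(\sigma)=(\ell-p_0,\ p_0+q_0-\ell,\ \ell-q_0).
\]
Every positive triple with sum $\ell$ corresponds to a point of this region.

\begin{lem}\label{lem: wrap}
Suppose $B$ has twist $\tau$ and the triples $\mathbf t(\sigma_j)$ are defined. Let $M$ be a stack of type $(\ell,b)$ with torus $Y$ and triples $\mathbf t(\sigma_j)$, whose twists have sum $\tau-\sum_j|\sigma_j|$. Then there are surfaces $X_\eta\to Y\oplus B$, and admissible tuples on them, such that $X_\eta\oplus_{z_2}\sigma_2\cdots\oplus_{z_r}\sigma_r\to M$.
\end{lem}

\begin{proof}
Obtain $X_\eta$ by tilting the slit in $Y$, and the circumference of $B$, to the vector $(\ell,-\eta)$. A horizontal slit of length $L=|\sigma|$, starting in the interior of the tilted cylinder, winds around it inside a band of width $O(\eta)$.

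We follow the upward vertical flow through this band, using the coordinate $u$ along the slit. A leaf enters at some $u\in[0,\ell)$. It then moves by $u\mapsto\sigma(u)+\ell$ until it exits at some $u'\in[L,L+\ell)$. Compare this with the rotation $R$ by $p$ on the circle $[0,p+q)$. We have
\[
\sigma(u)+\ell=
\begin{cases}
R(u)&u\in[0,\lambda_1),\\
R^2(u)&u\in[\lambda_1,L),
\end{cases}
\qquad R(u')=u'-L,
\]
and none of the intermediate points lies in $[0,\ell)$. Thus $u\mapsto u'-L$ is the first return map of $R$ to $[0,\ell)$.

Inducing $R$ on $[0,\max(p,q))$ performs one step of the Euclidean algorithm. So we may replace $(p,q)$ by $(p_0,q_0)$. The first return map then translates the intervals
\[
[0,\ell-p_0),\qquad[\ell-p_0,q_0),\qquad[q_0,\ell)
\]
by $p_0$, $p_0-q_0$ and $-q_0$ respectively. It therefore reverses three arcs with lengths $\mathbf t(\sigma)$.

As a map of the circle it has three discontinuities. Hence all three downward separatrices of the new singularity leave the band, and likewise all three upward ones. Enlarge the band by collars of fixed height and cut along these separatrices. We obtain three parallelograms, whose widths and gluing pattern do not depend on $\eta$. As $\eta\to0$ they converge to the corresponding parallelograms for the regluing of a closed leaf by this exchange of arcs.

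Now place the $r-1$ slits at the heights prescribed by $M$. The exit coordinate $u'-L$ is measured from the right endpoint of the slit, so the limiting twists have sum $\tau-\sum_j|\sigma_j|$. Sliding the slits horizontally realizes all twists with this sum.
\end{proof}

\begin{lem}\label{lem: counting}
Let $\Delta$ be a nonempty open set of positive triples with sum $\ell$, and let $O'\subset\HH(2)$ be open and nonempty. The set of seams $\sigma$ such that $\mathbf t(\sigma)\in\Delta$, and such that $Y\oplus\sigma\in O'$ for some torus $Y$, is open and nonempty.
\end{lem}

\begin{proof}
Both conditions are open. We compare their densities in the quadrant of seams.

Choose $c_0>0$ and a nonempty open set $D\subset[c_0,\ell]^2$ of pairs $(p_0,q_0)$ giving triples in $\Delta$. Let $A$ range over the matrices in $\SL_2(\Z)$ with nonnegative entries. The Euclidean algorithm takes $AD$ to $D$, so the sets $AD$ are disjoint, and they have equal areas. The map $A\mapsto(m,n)=A(1,1)$ is a bijection onto the coprime pairs of positive integers, and
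\[
AD\subset[c_0m,\ell m]\times[c_0n,\ell n].
\]
If $c_0m>\ell$, $\ell m<c_0n$ and $\ell n\le S$, then every point of $AD$ comes from a seam with $|\sigma|\le S$. For large $S$ the number of such coprime pairs is at least a constant times $S^2$. The map $\sigma\mapsto(p,q)$ preserves area. Hence there is $c>0$ such that, for all large $S$, the seams with $|\sigma|\le S$ and $\mathbf t(\sigma)\in\Delta$ have area at least $cS^2$.

For almost every $\sigma$ with $|\sigma|=1$ there is a torus $Y$ with $Y\oplus\sigma$ generic. By Proposition \ref{prop: generic}, $e^t\sigma$ then satisfies the second condition for a set of $t$ of density one. Let $\beta(t)$ be the proportion of seams of length $e^t$ which fail the second condition. By dominated convergence the Ces\`aro means of $\beta$ tend to zero. The same then holds for $T\mapsto e^{-2T}\int_{-\infty}^T\beta(t)e^{2t}\,dt$. So for arbitrarily large $S$, the seams with $|\sigma|\le S$ failing the second condition have area less than $cS^2$.
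\end{proof}

\begin{prop}\label{prop: double}
If $\kappa_j=(2)$ for all $j$, then for every nonempty open $O\subset\HH$ the set $\{\mu\in\CC:\mu(O)>0\}$ is dense in $\CC$.
\end{prop}

\begin{proof}
Fix a simple measure $\nu_0=\nu(X;\bs)$ with $X$ ergodic, continuous functions $f_1,\dots,f_n$ bounded by $1$, and $\vre\in(0,1)$. Let
\[
\VV=\{\mu:|\mu(f_i)-\nu_0(f_i)|<\vre\text{ for all }i\},
\]
and fix $b>0$ with $(r-1)b<\vre$. We will find a simple measure which charges $O$ and is within $3\vre$ of $\nu_0$ on each $f_i$.

\smallskip
\textbf{Step 1: choice of the cylinder.} By Lemma \ref{lem: continuity}(b), there is a neighborhood $O_1$ of $X$ such that $\nu(Y;B,\bs)\in\VV$ whenever $Y\oplus B\in O_1$, $Y$ is aperiodic, and $B$ has area $b$.

As in the proof of Lemma \ref{lem: density}, small changes of horizontal periods preserve the property of being a stack, and that of having the form $Y\oplus B$. So there are generic surfaces of both kinds with cylinder area $b$. Their $P$-orbits consist of surfaces of the same kinds, with $g_t$ multiplying the circumference by $e^t$. Apply the last assertion of Proposition \ref{prop: generic} to both, and intersect the two sets of density one. We obtain a single $\ell$ for which $O$ contains a stack of type $(\ell,b)$ and $O_1$ contains a surface $Y\oplus B$ with circumference $\ell$. We may take $Y$ aperiodic.

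Fix $B$, and let $\tau$ be its twist. Since $O$ is open, there are nonempty open sets $Q$ of tori, $\Delta_2,\dots,\Delta_r$ of triples, and $\Theta\subset\R/\ell\Z$ with the following property. Any torus in $Q$, triples in the $\Delta_j$, and sum of twists in $\Theta$ are realized by some stack of type $(\ell,b)$ in $O$.

\smallskip
\textbf{Step 2: choice of the seams.} For $j=2,\dots,r$ in turn, use Lemma \ref{lem: counting} to replace $(Y,\sigma_j)$ by a pair $(Y^*,\sigma_j^*)$ with $Y^*$ aperiodic, $\mathbf t(\sigma_j^*)\in\Delta_j$, and $Y^*\oplus\sigma_j^*$ close to $Y\oplus\sigma_j$. By \eqref{eq: exchange} and Lemma \ref{lem: continuity}(a) we can keep the measure in $\VV$. After renaming, we have
\[
\nu(Y;B,\bs)\in\VV,\qquad\mathbf t(\sigma_j)\in\Delta_j\quad(2\le j\le r).
\]
Write $\sigma_r=(\lambda_1,\lambda_2)$ and $p=\lambda_2+\ell$. Since $\sigma_r$ was chosen from an open set, we may assume $p/\ell\notin\Q$.

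\smallskip
\textbf{Step 3: adjusting the torus and the twist.} Lengthening the first edge of $\sigma_r$ by $s=np$ replaces $(p,q)$ by $(p,q+np)$, and so does not change $\mathbf t(\sigma_r)$. On this edge the displacement is $a=\lambda_2$.

Choose a horizontally periodic torus $Y_0$, of circumference $\ell_0$ and height $h_0$, such that $Y_0\oplus\sigma_r$ is very close to $Y\oplus\sigma_r$, the orbit $UY_0$ meets $Q$, and the numbers
\[
1,\quad\frac p\ell,\quad\frac p{\ell_0},\quad\frac p{\ell_0-\lambda_2}
\]
are linearly independent over $\Q$. By Kronecker's theorem there is a large $n$ for which $s=np$ satisfies the hypothesis of Lemma \ref{lem: stretch} for $Y_0$, and
\[
u_{-s/h_0}Y_0\in Q,\qquad\tau-\sum_j|\sigma_j|-s\in\Theta.
\]
Put $\bs^*=(\sigma_2,\dots,\sigma_{r-1},\sigma_r^s)$. Lemma \ref{lem: stretch} gives an aperiodic $W\in Q$ with $W\oplus\sigma_r^s$ close to $Y\oplus\sigma_r$. Using \eqref{eq: exchange} once more, we can ensure that $\alpha=\nu(W;B,\bs^*)\in\VV$.

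\smallskip
\textbf{Step 4: conclusion.} By Lemma \ref{lem: wrap}, there are surfaces $X'$ arbitrarily close to $W\oplus B$ on which some admissible placement of $\bs^*$ gives a surface in $O$. This is an open condition on $X'$ and on the placement, so we may take $X'$ aperiodic and of area one. Then $\nu(X';\bs^*)$ is simple and charges $O$.

On the other hand, $\nu(W\oplus B;\bs^*)\ge(1-b)^{r-1}\alpha$, and $1-(1-b)^{r-1}<\vre$. By Lemma \ref{lem: continuity}(a), for $X'$ close enough to $W\oplus B$ we have $|\nu(X';\bs^*)(f_i)-\alpha(f_i)|<2\vre$ for all $i$.
\end{proof}

\section{Proof of the main results}\label{sec: proofs}
\begin{prop}\label{prop: residual}
The measures which are ergodic for $\Rel_{tv}$ and satisfy {\rm(a)--(d)} form a residual subset of $\CC$.
\end{prop}

\begin{proof}
We treat the properties one at a time. Fix a distance on $\HH$ which is locally bi-Lipschitz equivalent to the Euclidean distance in period coordinates, and a countable dense set $\{f_i\}\subset C_c(\HH)$.

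\emph{Full support.} For $O$ open and nonempty, $\{\mu\in\CC:\mu(O)>0\}$ is open. It is dense by Proposition \ref{prop: components}(ii), Corollary \ref{cor: amalgam} and Proposition \ref{prop: double}. Intersect over a countable base.

\emph{Dimension.} A simple measure is carried by countably many smooth images of open subsets of $\R^{2r-2}$. Hence for each $N$ it gives mass greater than $1-2^{-N}$ to a finite union of open balls whose radii $\varrho_i$ satisfy $\sum_i\varrho_i^{2r-2+1/N}<2^{-N}$. For fixed $N$, the existence of such a union is an open condition on the measure. If it holds for all $N$, then almost every point lies in all but finitely many of these unions. The set of such points has Hausdorff dimension at most $2r-2$, which is less than $\dim\HH$.

\emph{Weak mixing.} The flow $\Rel_{tv}$ is weakly mixing for $\mu$ if and only if for all $i,j$,
\[
\inf_{T>0}\iint\Bigl|\frac1T\int_0^Tf_i(\Rel_{tv}q)f_j(\Rel_{tv}q')\,dt-\mu(f_i)\mu(f_j)\Bigr|\,d\mu(q)\,d\mu(q')=0.
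\]
For fixed $T$ the integral is continuous in $\mu$, so this is a $G_\delta$ condition. It holds for the measures of Lemma \ref{lem: dense families}(ii), since products and factors of weakly mixing flows are weakly mixing. Weak mixing of $\Rel_{tv}$ implies ergodicity and weak mixing of $Z_0$.

\emph{Absence of mixing.} For each $N$, the existence of $t>N$ with
\begin{equation}\label{eq: rigid}
\int\min\{1,\operatorname{dist}(q,\Rel_{tv}q)\}\,d\mu(q)<\frac1N
\end{equation}
is an open condition on $\mu$. It holds for toral measures, indeed for a set of $t$ of positive lower density. So for residually many $\mu$ there are $t_n\to\infty$ with $\Rel_{t_nv}\to\mathrm{Id}$ in measure. As $\mu$ has full support, this excludes mixing.

\emph{Typical surfaces.} For a $G_\delta$ set $E\subset\HH$, the condition $\mu(E)=1$ is $G_\delta$. Taking $E$ to be the set of generic surfaces and using Lemma \ref{lem: dense families}(iii), we get that residually almost every surface has a dense $G$-orbit.

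The ergodic surfaces also form a $G_\delta$ set. Indeed, locally in the stratum, ergodicity says that for each of countably many test functions, the $L^1$-distance between the time average up to time $T$ and the space average has infimum zero. For fixed $T$ this distance varies continuously with the surface. Inserting seams preserves ergodicity, so Lemma \ref{lem: dense families}(ii) applies.

Finally, the surfaces with a horizontal saddle connection of length at most $N$ form a closed, proper, $Z_1$-invariant subset of $\hat\HH$. It is null for any ergodic measure of full support.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The space $\CC$ has no isolated points. An isolated point would be toral, and would also be weakly mixing by Proposition \ref{prop: residual}, whereas a toral measure is non-atomic and has discrete spectrum.

For each $N$, consider the pairs $(\mu,\mu')\in\CC^2$ for which some $t>N$ satisfies \eqref{eq: rigid} and also
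\[
\Bigl|\int f_i\cdot(f_j\circ\Rel_{tv})\,d\mu'-\mu'(f_i)\mu'(f_j)\Bigr|<\frac1N\qquad(i,j\le N).
\]
They form an open set. It contains every pair with $\mu$ toral and $\mu'$ weakly mixing, since the first condition then holds on a set of positive lower density and the second on a set of density one. So it is dense. If a pair of fully supported measures satisfies these conditions for all $N$, then there is a sequence of times along which the first flow is rigid and the second is mixing. The two flows are therefore not isomorphic.

By Mycielski's theorem \cite[Thm.~19.1]{Kechris} and Proposition \ref{prop: residual}, every nonempty open subset of $\CC$ contains a Cantor set of ergodic measures satisfying (a)--(d), with pairwise non-isomorphic flows. Since $m_\HH\in\CC$ by Proposition \ref{prop: MV}, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: convex}]
By Proposition \ref{prop: components}(ii) and Corollary \ref{cor: amalgam}, the set $\CC$ is convex. It contains $m_\HH$, and the required measures are dense in it by Proposition \ref{prop: residual}. It is infinite-dimensional because distinct ergodic measures are linearly independent.
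\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: orbits}]
If $\mu$ is ergodic and satisfies (a) and (b), then $\mu$-a.e.\ point equidistributes for $\mu$. These points have dense orbits, and they form a dense subset of $\HH$. Now let $\VV\subset\Prob(\HH)$ be an open set meeting $\CC$. It contains such a $\mu$. So for each $N$, the set of $q\in\hat\HH$ whose average up to some time $T>N$ lies in $\VV$ is open and dense in $\hat\HH$. Intersecting over $N$ and over a countable base, we find that for residually many $q$ the averages accumulate at every element of $\CC$.
\end{proof}

\section{Checking the components of strata}\label{sec: components}
It remains to prove Proposition \ref{prop: components}. Suppose all orders are even, and denote spin parity by $\varphi\in\Z/2\Z$. Recall from \cite{KZ} that
\[
\varphi=\sum_i(1+\operatorname{ind}\alpha_i)(1+\operatorname{ind}\beta_i),
\]
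where $\alpha_i,\beta_i$ is a symplectic basis of smooth curves and $\operatorname{ind}$ is the turning number. Inserting a seam modifies a surface inside a disc. We can take a symplectic basis of the original surface outside this disc, and complete it by curves in the modified disc. The contribution of the new curves does not depend on the original surface. Since tori are odd, we obtain
\begin{equation}\label{eq: parity}
\varphi(X\oplus_z\sigma)=\varphi(X)+\varphi(Y\oplus\sigma)+1.
\end{equation}

\begin{lem}\label{lem: two tori}
Let $\kappa\ne(2)$ be a nonempty list of positive integers with even sum. Then $\HH(\kappa)$ contains a surface formed from two tori by a double seam. If all entries of $\kappa$ are even, there are such surfaces of both parities.
\end{lem}

\begin{proof}
Suppose a surface is made of two horizontal cylinders $C,C'$, each of which has a saddle connection occurring on both its top and its bottom. Closing up each cylinder as in the proof of Lemma \ref{lem: density} shows that the surface has the required form. We first give five such examples, listing the saddle connections on each boundary from left to right:
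\[
\begin{array}{c|c|c|c}
\text{top of }C&\text{bottom of }C&\text{top of }C'&\text{bottom of }C'\\ \hline
e_1\cdots e_mf&f'e_m\cdots e_1&e'_1\cdots e'_nf'&fe'_n\cdots e'_1\\
e\,f_1f_2&e\,f'&e'f'&e'f_2f_1\\
e\,f_1f_2&e\,f'_1f'_2&e'f'_2f'_1&e'f_2f_1
\end{array}
\]

In the first row, rotating each cylinder by $\pi$ defines an involution with $m+n+4$ regular fixed points. For $(m,n)=(1,1),(2,1),(2,2)$ we obtain surfaces in $\HH(1,1)$, $\HH^{\mathrm{hyp}}(4)$ and $\HH^{\mathrm{hyp}}(2,2)$.

The second and third rows give surfaces in $\HH(4)$ and $\HH(2,2)$. Choose the lengths so that the circumferences differ, and so that the top and bottom of $C$ have different lists of lengths. An involution with derivative $-\mathrm{Id}$ would preserve $C$ and exchange its top and bottom, which is impossible. So these two surfaces lie in the odd components, by (F4).

We now modify the examples by two operations inside the first torus. Both insert a short seam on the horizontal line of the existing slit, and so preserve the required form, with a longer slit.
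\begin{itemize}
\item If the new seam is disjoint from the slit, the operation adds singularities with any prescribed list of orders of even sum.
\item If the new seam has type $\HH(2)$ and abuts the slit at an endpoint, the operation raises the order of that endpoint by $2$.
\end{itemize}
When all orders are even, the first operation changes the parity by an amount depending only on the seam, by \eqref{eq: parity}. So does the second. It is a limit of the first, and parity is constant in families of forms with even zeros \cite[\S3]{KZ}.

If $\kappa$ has an odd entry then it has at least two. We start from $\HH(1,1)$, where the two ends of the slit are the two singularities. If all entries are even and one of them is at least $4$, we start from the two examples in $\HH(4)$. Otherwise $\kappa=(2,\dots,2)$ has at least two entries, and we start from the two examples in $\HH(2,2)$. In each case the two operations lead to $\HH(\kappa)$.
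\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: components}]
For any choice of the $\HH_j$, the surfaces in (i) lie in $\HH(a_1,\dots,a_k)$. We claim that they do not lie in a hyperelliptic component. By (F4) we need only consider $k=r=2$ with $a_1=a_2$. Perturb $z_2$ and the edge lengths, so that the horizontal saddle connections at the first singularity are those of $X$, and some edge of $\sigma_2$ has a length different from all of theirs. Then no involution with derivative $-\mathrm{Id}$ exchanges the two singularities. This proves the claim.

If $\kappa_j=(2)$ for all $j$, take $\HH_j=\HH(2)$. By \eqref{eq: parity} the surfaces in (i) are odd, so they lie in $\HH$.

Otherwise, number the classes so that $\kappa_1\ne(2)$. Choose $\HH_2,\dots,\HH_r$ arbitrarily, and let $\HH_1$ be a component provided by Lemma \ref{lem: two tori}, so that (ii) holds. If some $a_i$ is odd, there is only one non-hyperelliptic component, and (i) follows. If all the $a_i$ are even, then by \eqref{eq: parity} the surfaces in (i) have parity $\sum_j\varphi(\HH_j)+r-1$. Lemma \ref{lem: two tori} allows us to choose $\varphi(\HH_1)$ so that this is the parity of $\HH$.
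\end{proof}

\end{document}
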